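\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\surj}{\twoheadrightarrow}

\begin{document}

\title{Residually finite covers of countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how small the kernel of a surjection from a residually finite group onto a given group can be. We show that every countable group is the quotient of a countable residually finite group by a locally finite normal subgroup. For finitely generated groups the number of generators can be preserved. In particular, every countable amenable group is a quotient of a residually finite amenable group. It also follows that soficity passes to quotients by amenable normal subgroups only if all groups are sofic.

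The cover comes from the telescoping construction that Ghasemi and Kubi\'s use for AF-algebras. We apply it to a sequence of virtually special hyperbolic groups in which the lifts of the finite subgraphs of a given Cayley graph stay convex and become finite, one size at a time.
\end{abstract}

\maketitle

\section{Introduction}

Free groups are residually finite, so every group $G$ is a quotient of a residually finite group. Such a cover remembers very little about $G$, and one would like to have a cover whose kernel is small enough for the properties of $G$ to survive. The basic test case is the following question.
\begin{quote}
\emph{Is every countable amenable group a quotient of a residually finite amenable group?}
\end{quote}
More generally, one can ask which groups are quotients of residually finite groups by amenable normal subgroups. We have not traced these questions to a printed source, and to our knowledge they have not been answered. We answer both.

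The first question has a positive answer for solvable groups, since free solvable groups are residually finite \cite{Gruenberg}. It also has a positive answer for amenable groups that are locally embeddable into finite groups, or LEF \cite{VG}. Indeed, a countable LEF group embeds into a quotient $\prod_k Q_k/\bigoplus_k Q_k$ with all $Q_k$ finite, and its preimage in the product is a cover of the required kind. However, a finitely presented LEF group is already residually finite. Neither argument applies, for example, to the finitely presented simple amenable group announced in \cite{OpenAI}. For an arbitrary finitely presented group, Wise's version of the Rips construction \cite{WiseRips} gives a residually finite cover with finitely generated kernel, but that kernel contains nonabelian free groups.

For AF-algebras the corresponding problem has a short solution. Ghasemi and Kubi\'s \cite[Proposition 3.8]{GK} replace a sequence $(\mathcal B_k)$ of finite-dimensional $C^*$-algebras by the sequence $(\mathcal B_1\oplus\dots\oplus\mathcal B_k)$. The new connecting maps are left-invertible, so each finite-dimensional stage persists as a quotient of the new limit, and the old limit is recovered by factoring out the stored summands. This is the step that makes their Fra\"\i ss\'e limit surjectively universal. In Section \ref{sec-telescope} we apply the same construction to a sequence of residually finite groups, storing a finite quotient of each term. For groups, this is a form of the LEF argument above. It reduces our problem to finding a sequence of residually finite groups whose limit is an extension of $G$ with locally finite kernel.

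We build this sequence by Dehn filling, starting from a free group. Wise's malnormal special quotient theorem \cite{Wise,AGM} keeps the terms residually finite. The closest earlier construction is that of Agol, Groves and Manning \cite[Appendix]{Agol}, who use finitely many fillings to make the image of one quasiconvex subgroup finite. Limits of hyperbolic groups with infinite locally finite normal subgroups appear in \cite{OOS}, and Osajda \cite{Osajda} used limits of cubulated hyperbolic groups to obtain residually finite non-exact groups. Our difficulty is that infinitely many subgroups have to be made finite. Each filling must therefore keep all of the remaining ones quasiconvex, and how deep the filling is cannot depend on which of them we look at.

To this end we work in Section \ref{sec-sheets} with the components of the preimages of finite connected subgraphs of the Cayley graph of $G$, which we call sheets. The induction is on the number of edges of the subgraph. A similar induction occurs in the work of Auinger, Bitterlich and Otto on $F$-inverse covers \cite{ABO}. Each sheet that is about to be filled is equipped with an equivariant left inverse of its inclusion. In Section \ref{sec-rotations} we use these retractions to prove a Greendlinger-type lemma. The proof is a variant of the windmill arguments of \cite{DGO} and \cite{CMM}, based on inequalities of the kind axiomatized in \cite{BBF}. In Section \ref{sec-filling} we deduce that a single deep filling preserves the convexity and the intersection pattern of all sheets. Together these steps give our main result, which is proved as Theorem \ref{main}.

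\begin{theorem}\label{main-intro}
For every countable group $G$ there is a short exact sequence
$$1\longrightarrow L\longrightarrow E\longrightarrow G\longrightarrow 1$$
such that
\begin{itemize}
\item $E$ is countable and residually finite,
\item $L$ is locally finite.
\end{itemize}
If $G$ is generated by $d$ elements, then $E$ can be chosen to be generated by $d$ elements.
\end{theorem}

Some consequences are collected in Section \ref{sec-applications}. The first of them answers the question above.

\begin{corollary}
Every countable amenable group is a quotient of a residually finite amenable group, which can be taken to be torsion-free.
\end{corollary}

Thom \cite{Thom} observed that hyperlinearity passes to quotients by central subgroups. Theorem \ref{main-intro} shows that this extends to amenable normal subgroups only if every group is hyperlinear, and likewise for soficity (Corollary \ref{sofic}). The theorem also yields finitely generated residually finite torsion groups that are not exact (Corollary \ref{nonexact}).

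\section{Preliminaries}\label{sec-pre}

A group is \emph{locally finite} if its finitely generated subgroups are finite. Such groups are amenable, and by Schmidt's theorem an extension of one locally finite group by another is locally finite.

Throughout, $S$ is a nonempty finite set and $F$ is the free group on $S$. If $H$ is a quotient of $F$, then $\Cay(H)$ is the graph with vertex set $H$ and one edge from $h$ to $hs$ for each $(h,s)\in H\times S$. Loops and multiple edges are allowed. The group $H$ acts on $\Cay(H)$ on the left, freely on the vertices. If $N$ is normal in $H$, then $\Cay(H)\to\Cay(H/N)$ is a regular covering with deck group $N$. We write $d$ for the path metric, ignoring orientations. A subgraph $Y$ is \emph{convex} if it contains every geodesic between two of its vertices.

We need one standard fact about hyperbolic graphs.

\begin{lemma}\label{projection}
Suppose $X$ is a connected hyperbolic graph. There is $c\geq1$ with the following property. Let $Y$ be a nonempty convex subgraph, let $x,y$ be vertices of $X$, and let $p,q$ be vertices of $Y$ nearest to $x,y$, respectively. If $d(p,q)>c$, then
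$$d(x,y)\geq d(x,p)+d(p,q)+d(q,y)-c,$$
and every geodesic from $x$ to $y$ passes within $c$ of both $p$ and $q$.
\end{lemma}

\begin{proof}
Write $(a|b)_o$ for the Gromov product. Choose $\delta$ such that
$$(a|b)_o\geq\min\{(a|z)_o,(z|b)_o\}-\delta\qquad\text{and}\qquad d(o,[a,b])\leq(a|b)_o+\delta$$
for all vertices $a,b,z,o$ and all geodesics $[a,b]$. Since $[p,q]\subseteq Y$, we have $d(x,p)\leq(p|q)_x+\delta$, that is, $(x|q)_p\leq\delta$. Likewise $(p|y)_q\leq\delta$. If $d(p,q)>3\delta$, then $(y|q)_p>2\delta$, and hence $(x|y)_p\leq2\delta$. Therefore $d(x,y)\geq d(x,p)+d(p,q)+d(q,y)-6\delta$ and $d(p,[x,y])\leq3\delta$. The same holds for $q$, so $c=6\delta+1$ works.
\end{proof}

A group is \emph{virtually special} if it has a finite-index subgroup that is the fundamental group of a compact special cube complex. Finitely generated free groups are virtually special, and virtually special groups are residually finite \cite{HW}. A collection $P_1,\dots,P_t$ of subgroups of $H$ is \emph{almost malnormal} if $P_i\cap hP_jh^{-1}$ is infinite only when $i=j$ and $h\in P_i$. The only other fact about special groups that we use is the malnormal special quotient theorem.

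\begin{theorem}[Wise \cite{Wise}, see also \cite{AGM}]\label{MSQT}
Suppose $H$ is hyperbolic and virtually special, and $P_1,\dots,P_t$ is an almost malnormal collection of quasiconvex subgroups. There are finite-index normal subgroups $\dot P_i$ of $P_i$ with the following property. If $M_i\leq\dot P_i$ is a finite-index normal subgroup of $P_i$ for each $i$, then the quotient of $H$ by the normal closure of $M_1\cup\dots\cup M_t$ is hyperbolic and virtually special.
\end{theorem}

\section{Sequences of residually finite groups}\label{sec-telescope}

The limit of a sequence of residually finite groups may have no finite quotients at all, because a finite quotient of one term need not factor through the next. As in \cite[Proposition 3.8]{GK}, we repair this by carrying the earlier quotients along.

\begin{proposition}\label{telescope}
Suppose
$$F\surj H_1\xrightarrow{\ \psi_1\ }H_2\xrightarrow{\ \psi_2\ }H_3\xrightarrow{\ \psi_3\ }\cdots$$
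is a sequence of surjections with direct limit $H_\infty$, and every $H_k$ is residually finite. Then $F\to H_\infty$ factors through a residually finite quotient $E$ of $F$ such that the kernel of $E\to H_\infty$ is locally finite.
\end{proposition}

\begin{proof}
Choose a homomorphism $\rho_k$ from $H_k$ to a finite group $Q_k$ that is injective on the ball of radius $k$. Put
$$T_k=Q_1\times\dots\times Q_{k-1}\times H_k,$$
and let $T$ be the direct limit of these groups under the maps
$$T_k\to T_{k+1},\qquad(q_1,\dots,q_{k-1},h)\mapsto(q_1,\dots,q_{k-1},\rho_k(h),\psi_k(h)).$$
For $k>j$ the projections $T_k\to Q_j$ are compatible with the connecting maps, so they define a homomorphism $T\to Q_j$.

Suppose that all these homomorphisms kill the element represented by $(q_1,\dots,q_{k-1},h)\in T_k$. Take $j\geq k$ larger than the word length of $h$. The image of $h$ in $H_j$ lies in the ball of radius $j$ and is killed by $\rho_j$, so it is trivial. Hence our element is trivial in $T_j$. This shows that $T$ is residually finite.

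The last coordinates define a homomorphism $T\to H_\infty$. Its kernel is the increasing union of the finite groups $Q_1\times\dots\times Q_{k-1}\times\{1\}$. Let $E$ be the image of $T_1=H_1$ in $T$.
\end{proof}

If the groups $H_k$ are finite and $\rho_k$ is the identity, then the maps $T_k\to T_{k+1}$ are left-invertible, and this is the construction of \cite{GK}.

\section{Covers with convex sheets}\label{sec-sheets}

From now until the end of Section \ref{sec-filling} we fix a quotient $G$ of $F$ and put $\Gamma=\Cay(G)$. By a \emph{cover} we mean a quotient $H$ of $F$ through which $F\to G$ factors. Given a cover $H$, we write $X=\Cay(H)$ and $N=\ker(H\to G)$.

\begin{definition}
Let $A$ be a nonempty finite connected subgraph of $\Gamma$. A \emph{sheet over $A$} is a connected component of the preimage of $A$ in $X$. Its \emph{size} is the number of edges of $A$.
\end{definition}

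A sheet over $A$ is a connected covering space of $A$, and it may be infinite.

\begin{lemma}\label{sheets}
Suppose $H$ is a cover.
\begin{enumerate}
\item $H$ has finitely many orbits of sheets of each size.
\item If $P$ is the stabilizer in $H$ of a sheet $Y$, then $P\cap N$ has finite index in $P$ and finitely many orbits on the vertices of $Y$.
\item If $Y\subseteq B$ are sheets and $n\in N$ preserves $Y$, then $n$ preserves $B$.
\item If $Y,B$ are sheets and $Y\not\subseteq B$, then every component of $Y\cap B$ is a sheet of smaller size than $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $N$ permutes the sheets over a given $A$, and it is transitive on each fibre of $X\to\Gamma$. Since $G$ has finitely many orbits of connected subgraphs with a given number of edges, (1) follows. An element of $N$ that takes one vertex of a sheet into the same sheet preserves that sheet. This gives (3) and the second half of (2). If $Y$ lies over $A$, then the image of $P$ in $G$ acts freely on the finite vertex set of $A$. This gives the first half of (2).

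For (4), let $Y$ and $B$ lie over $A$ and $A'$. The component of $Y\cap B$ containing a vertex $v$ is the sheet through $v$ over the component $A''$ of $A\cap A'$ that contains the image of $v$. If $A''$ had as many edges as $A$, then $A''=A$. This sheet would then be $Y$, and so $Y\subseteq B$.
\end{proof}

\begin{definition}\label{admissible}
Let $k\geq0$. A cover $H$ is \emph{$k$-admissible} if it has the following properties.
\begin{enumerate}
\item[(S0)] $H$ is hyperbolic and virtually special.
\item[(S1)] Every sheet is convex.
\item[(S2)] For every $r$ there is $R$ such that the following holds for all sheets $B,C$. If $x_1,x_2$ are vertices of $B$ within $r$ of $C$, then either $d(x_1,x_2)\leq R$, or some component of $B\cap C$ is within $R$ of both $x_1$ and $x_2$.
\item[(S3)] Every sheet of size at most $k$ is finite.
\end{enumerate}
\end{definition}

Note that (S1) and (S2) concern sheets of all sizes, and that $R$ does not depend on the sheets.

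\begin{lemma}\label{free}
The cover $F$ is $0$-admissible.
\end{lemma}

\begin{proof}
Here $X$ is a tree, the sheets are subtrees, and the sheets of size $0$ are vertices. So only (S2) needs an argument, and we take $R=2r$. If $B\cap C$ is nonempty, then it is connected and contains the vertex of $C$ nearest to $x_i$, for $i=1,2$. If it is empty, then $x_1$ and $x_2$ have the same nearest vertex in $C$, and so $d(x_1,x_2)\leq2r$.
\end{proof}

\subsection{Retractions onto sheets}\label{sec-retractions}

Suppose $k\geq1$ and $H$ is a $(k-1)$-admissible cover. Let $\Y$ be the set of infinite sheets of size $k$. No member of $\Y$ contains another.

For $Y\in\Y$ and a vertex $x$ of $X$, choose a vertex $\pi_Y(x)$ of $Y$ nearest to $x$. Since $H$ acts freely on the set of pairs $(Y,x)$, we can do this so that
$$\pi_{hY}(hx)=h\pi_Y(x)\qquad(h\in H).$$
On vertices, $\pi_Y$ is a left inverse of the inclusion of $Y$. For nonempty sets of vertices $U,V$ put
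$$d_Y(U,V)=\diam\pi_Y(U\cup V),\qquad d_Y(U)=\diam\pi_Y(U).$$
Here we identify a subgraph with its vertex set and a vertex with a singleton. The function $d_Y$ satisfies the triangle inequality, and $d_{hY}(hU,hV)=d_Y(U,V)$.

\begin{lemma}\label{retractions}
There is $\theta\geq1$ such that the following hold for all $Y\in\Y$ and all vertices $x,y$.
\begin{enumerate}
\item[(R1)] If $d_Y(x,y)>\theta$, then $d(x,y)\geq d(x,Y)+d_Y(x,y)+d(y,Y)-\theta$.
\item[(R2)] If $x$ and $y$ are adjacent, then $d_Y(x,y)\leq\theta$.
\item[(R3)] If $B$ is a sheet of any size and $Y\not\subseteq B$, then $d_Y(B)\leq\theta$.
\item[(R4)] If $Z\in\Y$ and $Z\neq Y$, then $d_Y(x,Z)\leq\theta$ or $d_Z(x,Y)\leq\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be given by Lemma \ref{projection}, and let $R$ be given by (S2) for $r=c$. By (S3) and Lemma \ref{sheets}(1), the diameters of the sheets of size less than $k$ have a finite upper bound $D$. Put $\theta_0=c+2R+D$ and $\theta=\theta_0+c$. Then (R1) and (R2) follow from Lemma \ref{projection}.

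We prove (R3) with the bound $\theta_0$. Let $b_1,b_2$ be vertices of $B$, put $p_i=\pi_Y(b_i)$, and suppose $d(p_1,p_2)>c$. A geodesic from $b_1$ to $b_2$ lies in $B$ and passes within $c$ of $p_1$ and $p_2$. By (S2), either $d(p_1,p_2)\leq R$, or both vertices are within $R$ of one component of $Y\cap B$. That component has diameter at most $D$, by Lemma \ref{sheets}(4). In all cases $d(p_1,p_2)\leq\theta_0$.

For (R4), we may assume by symmetry that $d(x,Y)\leq d(x,Z)$. Put $p=\pi_Y(x)$. If $d_Z(x,p)>c$, then Lemma \ref{projection} gives $d(x,p)>d(x,Z)$, which is false. Hence $d_Z(x,Y)\leq c+d_Z(Y)\leq c+\theta_0=\theta$.
\end{proof}

Let $Y_1,\dots,Y_t$ represent the $H$-orbits in $\Y$, and let $P_i$ be the stabilizer of $Y_i$ in $H$.

\begin{lemma}\label{malnormal}
The subgroups $P_1,\dots,P_t$ are quasiconvex and form an almost malnormal collection.
\end{lemma}

\begin{proof}
The group $P_i$ acts cocompactly on the convex subgraph $Y_i$, so it is quasiconvex. If $Y_i\neq hY_j$, then $P_i\cap hP_jh^{-1}$ acts freely on $\pi_{Y_i}(hY_j)$. This set is finite by (R3), so the intersection is finite. If $Y_i=hY_j$, then $i=j$ and $h\in P_i$.
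\end{proof}

\section{Groups generated by deep subgroups of stabilizers}\label{sec-rotations}

We keep the setting of Section \ref{sec-retractions}. Suppose that for each $i$ we are given a normal subgroup $M_i$ of $P_i$ such that
\begin{equation}\label{deep}
d(y,my)\geq100\theta\quad\text{for all vertices $y$ of $Y_i$ and all }m\in M_i\setminus\{1\}.
\end{equation}
For $Y=hY_i$ put $M_Y=hM_ih^{-1}$. This does not depend on the choice of $h$. For $\OO\subseteq\Y$ let $K_\OO$ be the subgroup generated by the groups $M_Y$ with $Y\in\OO$. Then $K=K_\Y$ is the normal closure of $M_1\cup\dots\cup M_t$ in $H$. By \eqref{deep} and the equivariance of the retractions,
\begin{equation}\label{spin}
d_Y(x,mx)\geq100\theta\quad\text{for all vertices $x$ of $X$ and all }m\in M_Y\setminus\{1\}.
\end{equation}

\begin{lemma}\label{shorten}
Suppose $Y\in\Y$, $m\in M_Y\setminus\{1\}$ and $d_Y(mx,y)\leq27\theta$. Then $d(mx,y)<d(x,y)$.
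\end{lemma}

\begin{proof}
We have $d(mx,y)\leq d(x,Y)+27\theta+d(y,Y)$. On the other hand, $d_Y(x,y)\geq73\theta$ by \eqref{spin}, and so (R1) gives $d(x,y)\geq d(x,Y)+72\theta+d(y,Y)$.
\end{proof}

The next lemma says that such a shortening is always available inside a $K$-orbit.

\begin{lemma}\label{greendlinger}
If $u,v$ are distinct vertices in the same $K$-orbit, then there are $Y\in\Y$ and $m\in M_Y\setminus\{1\}$ such that $d_Y(mu,v)\leq24\theta$.
\end{lemma}

\begin{proof}
Call a pair $(W,\OO)$ a \emph{windmill} if $W$ is a nonempty set of vertices, $\OO\subseteq\Y$, both $W$ and $\OO$ are $K_\OO$-invariant, and
$$d_Z(W)\leq8\theta\quad\text{for every }Z\in\Y\setminus\OO.$$
We show how to enlarge a windmill. Let $V$ be the set of vertices within distance $1$ of $W$, and put
$$\NN=\{Z\in\Y\setminus\OO: d_Z(V)>2\theta\},\qquad K^*=K_{\OO\cup\NN},$$
$$W^*=K^*V,\qquad\OO^*=K^*(\OO\cup\NN).$$
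Both $V$ and $\NN$ are $K_\OO$-invariant, and $K_{\OO^*}=K^*$. We claim the following.
\begin{enumerate}
\item[(a)] If $g\in K^*\setminus K_\OO$, $x\in V$ and $y\in gV$, then $d_Y(mx,y)\leq24\theta$ for some $Y\in\Y$ and $m\in M_Y\setminus\{1\}$.
\item[(b)] $(W^*,\OO^*)$ is a windmill.
\end{enumerate}

By (R2) we have $d_Z(V)\leq10\theta$ for $Z\notin\OO$. Suppose $Y\in\NN$ and $Z\in\Y\setminus\{Y\}$. Since $d_Y(V)>2\theta$, some $w\in V$ satisfies $d_Y(w,Z)>\theta$, and then $d_Z(w,Y)\leq\theta$ by (R4). Thus $d_Z(V,Y)\leq d_Z(V)+\theta$. So for $Y\in\NN$ and $Z\neq Y$ we have
\begin{equation}\label{near}
d_Z(V,Y)\leq
\begin{cases}
11\theta&\text{if }Z\in\NN,\\
3\theta&\text{if }Z\notin\OO\cup\NN.
\end{cases}
\end{equation}

Let $g,x,y$ be as in (a). Since $\NN$ is $K_\OO$-invariant, we can write $g=m_1\cdots m_nh$ with $h\in K_\OO$, $m_j\in M_{Z_j}$ and $Z_j\in\NN$. Choose $n$ minimal. Then $n\geq1$, each $m_j$ is nontrivial, and $Z_j\neq Z_{j+1}$. Put $g_0=1$, $V_0=V$, and for $1\leq j\leq n$ put
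$$g_j=m_1\cdots m_j,\qquad V_j=g_jV,\qquad U_j=g_{j-1}Z_j=g_jZ_j,\qquad\mu_j=g_jg_{j-1}^{-1}.$$
Then $\mu_j\in M_{U_j}\setminus\{1\}$, $\mu_jV_{j-1}=V_j$, and $y\in V_n$. For $1\leq j<n$ the sheets $U_j$ and $U_{j+1}$ are distinct members of $g_j\NN$. Hence \eqref{near} gives
\begin{equation}\label{consecutive}
d_{U_j}(V_j,U_{j+1})\leq11\theta\qquad\text{and}\qquad d_{U_{j+1}}(V_j,U_j)\leq11\theta.
\end{equation}
We show that
\begin{equation}\label{ends}
d_{U_j}(x,V_{j-1})\leq12\theta\qquad\text{and}\qquad d_{U_j}(y,V_j)\leq12\theta\qquad(1\leq j\leq n).
\end{equation}
The first inequality holds for $j=1$, since $x\in V_0$. Suppose it holds for some $j<n$. By \eqref{spin} we have $d_{U_j}(V_{j-1},V_j)\geq100\theta$, so $d_{U_j}(x,U_{j+1})\geq77\theta$ by \eqref{consecutive}. Now (R4) gives $d_{U_{j+1}}(x,U_j)\leq\theta$, and \eqref{consecutive} gives the inequality for $j+1$. The second inequality is proved in the same way, by downward induction from $j=n$.

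Applying $\mu_j$ to the first inequality in \eqref{ends} and adding the second, we obtain
\begin{equation}\label{pivot}
d_{U_j}(\mu_jx,y)\leq24\theta\qquad(1\leq j\leq n).
\end{equation}
This proves (a).

The sets $W^*$ and $\OO^*$ are $K^*$-invariant. So for (b) it is enough to show that $d_Z(x,y)\leq8\theta$ whenever $Z\in\Y\setminus\OO^*$, $x\in V$, $y\in gV$ and $g\in K^*$. If $g\in K_\OO$, then $d_Z(x,y)\leq d_Z(V)\leq2\theta$. Otherwise we use the notation above and consider the sequence
$$x,\ U_1,\ \dots,\ U_n,\ y.$$
Since $Z\notin g_j(\OO\cup\NN)$ for every $j$, it follows from \eqref{near} that consecutive terms have $d_Z$-distance at most $6\theta$. By \eqref{spin} and \eqref{pivot} we have $d_{U_j}(x,y)\geq76\theta$, so $d_{U_j}(x,Z)>\theta$ or $d_{U_j}(y,Z)>\theta$. By (R4), every term of the sequence is therefore within $d_Z$-distance $\theta$ of $x$ or of $y$. Consider the last term that is within $\theta$ of $x$. Either it is $y$, or the next term is within $\theta$ of $y$. In both cases $d_Z(x,y)\leq8\theta$. This proves (b).

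Now start with the windmill $(W_0,\OO_0)=(\{u\},\emptyset)$ and define $(W_{i+1},\OO_{i+1})=(W_i^*,\OO_i^*)$. The set $W_i$ contains the ball of radius $i$ around $u$. Every $Z\in\Y$ is unbounded and $\pi_Z$ is the identity on $Z$, so $d_Z(W_i)\to\infty$. Hence $\Y=\bigcup_i\OO_i$, and $K$ is the increasing union of the groups $K_{\OO_i}$. Write $v=gu$ with $g\in K\setminus\{1\}$, and choose $i$ such that $g\in K_{\OO_{i+1}}\setminus K_{\OO_i}$. Then (a), applied to $(W_i,\OO_i)$ with $x=u$ and $y=v$, completes the proof.
\end{proof}

\section{Filling the sheets}\label{sec-filling}

\begin{theorem}\label{step}
Suppose $k\geq1$ and $H$ is a $(k-1)$-admissible cover. Then there is a normal subgroup $K$ of $H$, contained in $N$, such that $H/K$ is a $k$-admissible cover.
\end{theorem}

\begin{proof}
We use the notation of Section \ref{sec-retractions}. If $\Y$ is empty, take $K=\{1\}$. Otherwise, by Lemma \ref{malnormal}, we can apply Theorem \ref{MSQT} to obtain subgroups $\dot P_i$.

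Choose representatives for the finitely many $P_i$-orbits of vertices of $Y_i$. Only finitely many elements of $P_i$ move one of these representatives by less than $100\theta$. The group $P_i$ is residually finite, and $\dot P_i\cap N$ has finite index in it. So there is a finite-index normal subgroup $M_i$ of $P_i$ that is contained in $\dot P_i\cap N$ and contains none of these elements except $1$. By normality, $M_i$ satisfies \eqref{deep}.

Let $M_Y$ and $K$ be as in Section \ref{sec-rotations}. Then $K\leq N$, so $\bar H=H/K$ is a cover. We denote the covering $X\to\bar X=\Cay(\bar H)$ by $x\mapsto\bar x$. By path lifting, the sheet through $x$ over a subgraph $A$ maps onto the sheet through $\bar x$ over $A$.

Condition (S0) for $\bar H$ holds by Theorem \ref{MSQT}. A sheet of size at most $k$ in $\bar X$ is the image of a finite sheet or of some $Y\in\Y$. The group $M_Y$ has finitely many orbits on $Y$, so (S3) holds. Let $\bar D$ bound the diameters of the sheets of size at most $k$ in $\bar X$.

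Call a pair of vertices $x,y$ of $X$ \emph{tight} if $d(x,y)=d(\bar x,\bar y)$. The endpoints of a lift of a geodesic of $\bar X$ form a tight pair. By Lemma \ref{shorten},
\begin{equation}\label{tight}
d_Y(mx,y)>27\theta\quad\text{if the pair $x,y$ is tight, $Y\in\Y$ and }m\in M_Y\setminus\{1\}.
\end{equation}

To see (S1), let $\bar\gamma$ be a geodesic between two vertices of a sheet $\bar B$. Lift it to a geodesic $\gamma$ from $x$ to $y$, and let $B$ be the sheet through $x$ that maps onto $\bar B$. Choose $z\in B\cap Ky$ nearest to $y$, and suppose $z\neq y$. By Lemmas \ref{greendlinger} and \ref{shorten} there are $Y\in\Y$ and $m\in M_Y\setminus\{1\}$ such that
$$d_Y(mz,y)\leq24\theta\qquad\text{and}\qquad d(mz,y)<d(z,y).$$
If $Y\subseteq B$, then $mz\in B$ by Lemma \ref{sheets}(3), contrary to the choice of $z$. If $Y\not\subseteq B$, then $d_Y(x,z)\leq\theta$ by (R3). Hence $d_Y(mx,y)\leq25\theta$, contrary to \eqref{tight}. Therefore $y=z\in B$. Since $B$ is convex, $\gamma$ lies in $B$, and so $\bar\gamma$ lies in $\bar B$.

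To see (S2), fix $r$ and let $R$ be the corresponding constant for $H$. Suppose $\bar B,\bar C$ are sheets in $\bar X$, and $\bar x_i\in\bar B$, $\bar y_i\in\bar C$ are vertices with $d(\bar x_i,\bar y_i)\leq r$ for $i=1,2$. Lift $\bar x_1,\bar y_1$ to a tight pair $x_1,y_1$. Let $B\ni x_1$ and $C\ni y_1$ be sheets that map onto $\bar B$ and $\bar C$. Consider the triples $(x_2,z,y_2)$ of vertices such that
\begin{itemize}
\item $x_2\in B$ lies over $\bar x_2$, and $y_2\in C$ lies over $\bar y_2$,
\item $z$ lies over $\bar y_2$, and the pair $x_2,z$ is tight.
\end{itemize}
Such triples exist. Choose one for which $d(z,y_2)$ is minimal.

If $z=y_2$, then $x_1$ and $x_2$ are both within $r$ of $C$. We apply (S2) in $X$ and project. This shows that either $d(\bar x_1,\bar x_2)\leq R$, or a component of $\bar B\cap\bar C$ is within $R$ of both $\bar x_1$ and $\bar x_2$.

Suppose $z\neq y_2$. As before, there are $Y\in\Y$ and $m\in M_Y\setminus\{1\}$ with
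$$d_Y(mz,y_2)\leq24\theta\qquad\text{and}\qquad d(mz,y_2)<d(z,y_2).$$
If $Y\subseteq B$, then the triple $(mx_2,mz,y_2)$ contradicts minimality. If $Y\subseteq C$, then $(x_2,z,m^{-1}y_2)$ does. So (R3) gives
$$d_Y(x_1,x_2)\leq\theta\qquad\text{and}\qquad d_Y(y_1,y_2)\leq\theta.$$
If $d_Y(x_2,z)\leq\theta$, then
$$d_Y(mx_1,y_1)\leq d_Y(x_1,z)+d_Y(mz,y_2)+d_Y(y_2,y_1)\leq27\theta.$$
If $d_Y(x_1,y_1)\leq\theta$, then
$$d_Y(mz,x_2)\leq d_Y(mz,y_2)+d_Y(y_2,x_2)\leq27\theta.$$
Each of these contradicts \eqref{tight}. Hence $d_Y(x_1,y_1)>\theta$ and $d_Y(x_2,z)>\theta$, and (R1) shows that $x_1$ and $x_2$ are within $r$ of $Y$. The image of $Y$ in $\bar X$ is a sheet of size $k$, so $d(\bar x_1,\bar x_2)\leq2r+\bar D$. Thus (S2) holds for $\bar H$ with the constant $\max\{R,2r+\bar D\}$.
\end{proof}

\section{Residually finite covers}\label{sec-main}

\begin{theorem}\label{main}
Every countable group $G$ is isomorphic to $E/L$, where $E$ is countable and residually finite and $L$ is a locally finite normal subgroup of $E$. If $G$ is a quotient of $F$, then $E$ can be chosen to be a quotient of $F$ through which $F\to G$ factors.
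\end{theorem}

\begin{proof}
Suppose first that $G$ is a quotient of $F$. By Lemma \ref{free} and Theorem \ref{step} there is a sequence of covers
$$F=H_0\surj H_1\surj H_2\surj\cdots$$
in which $H_k$ is $k$-admissible, and in particular residually finite. Its direct limit $H_\infty$ maps onto $G$.

We claim that the kernel of $H_\infty\to G$ is locally finite. Let $w_1,\dots,w_n\in F$ be words that are trivial in $G$. They label closed paths at the vertex $1$ of $\Gamma$. These paths lie in a finite connected subgraph $A$, say with $k$ edges. The sheet over $A$ through the vertex $1$ of $\Cay(H_k)$ contains the image of $\langle w_1,\dots,w_n\rangle$ in $H_k$, and it is finite by (S3). So the image of $\langle w_1,\dots,w_n\rangle$ in $H_\infty$ is finite, as claimed.

Proposition \ref{telescope} gives a residually finite quotient $E$ of $F$ that maps onto $H_\infty$ with locally finite kernel. The kernel $L$ of $E\to G$ is an extension of one locally finite group by another, so it is locally finite.

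An arbitrary countable group $G$ embeds into a two-generated group $G_1$ \cite{HNN}. Let $E_1\to G_1$ be as above, and let $E$ be the preimage of $G$ in $E_1$.
\end{proof}

\begin{remark}
The finite subgroups of $L$ cannot in general all be nilpotent. Suppose that $G$ is infinite, finitely generated and has no nontrivial finite quotients. Suppose also that $E$ is finitely generated and that $L$ is locally finite and locally nilpotent. Since $G$ is perfect, there is a finite subgroup $P\leq L$ with $E=P[E,E]$. Every finite quotient of $E$ is the image of $L$. It is therefore nilpotent, and hence it is the image of $P$. So the finite quotients of $E$ have bounded order, and $E$ is not residually finite.
\end{remark}

\section{Amenable groups and approximation properties}\label{sec-applications}

\subsection{Covers within a class of groups}

\begin{corollary}\label{classes}
Let $\mathcal C$ be the class of amenable groups, of elementary amenable groups, of torsion groups, or of groups without nonabelian free subgroups. Every countable group in $\mathcal C$ is a quotient of a countable residually finite group in $\mathcal C$. The same holds with ``$d$-generated'' in place of ``countable''.
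\end{corollary}

\begin{proof}
For each of these classes, if $L$ is locally finite and $E/L\in\mathcal C$, then $E\in\mathcal C$. Apply Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{torsion-free}
Every countable group is the quotient of a countable torsion-free residually finite group by an amenable normal subgroup. In particular, every countable amenable group is a quotient of a torsion-free residually finite amenable group.
\end{corollary}

\begin{proof}
As in the proof of Theorem \ref{main}, we may assume that $G$ is a quotient of $F$. Write the group $E$ of that theorem as $F/J$. The group $F/[J,J]$ is torsion-free \cite{Higman}. It embeds into the wreath product $\mathbb Z^S\wr E$ \cite{Magnus}, which is residually finite because $\mathbb Z^S$ is abelian and both factors are residually finite \cite{Gruenberg}. The kernel of $F/[J,J]\to G$ has the abelian normal subgroup $J/[J,J]$ with quotient $L$, so it is amenable.
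\end{proof}

\subsection{Quotients by amenable normal subgroups}

Residually finite groups are sofic and hyperlinear, and a group is sofic (or hyperlinear) if all of its finitely generated subgroups are; see \cite{Pestov}. So Theorem \ref{main} has the following immediate consequence.

\begin{corollary}\label{sofic}
The following are equivalent.
\begin{enumerate}
\item Every quotient of a finitely generated residually finite group by a locally finite normal subgroup is sofic.
\item Every quotient of a sofic group by an amenable normal subgroup is sofic.
\item Every group is sofic.
\end{enumerate}
The same holds with ``hyperlinear'' in place of ``sofic''.
\end{corollary}

Finally, any invariant that ignores amenable normal subgroups takes the same values on residually finite groups as on all countable groups. Exactness is one example, and it gives a strengthening of the existence theorem of \cite{Osajda}.

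\begin{corollary}\label{nonexact}
There is a finitely generated residually finite torsion group that is not exact.
\end{corollary}

\begin{proof}
Coulon and Gruber \cite{CG} constructed a finitely generated group $G$ of finite exponent that does not have property A, and hence is not exact. The group $E$ given by Theorem \ref{main} is a finitely generated residually finite torsion group. Since $L$ is amenable, $C^*_r(G)$ is a quotient of $C^*_r(E)$. Quotients of exact $C^*$-algebras are exact by Kirchberg's theorem (see \cite[Chapter 9]{BO}), so $E$ is not exact.
\end{proof}

\end{document}
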